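\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{Lem}{Lemma}
\newtheorem{Thm}{Theorem}
\newtheorem{Def}{Definition}
\def\polylog{\operatorname{polylog}}
\def\hub{\operatorname{hub}}
\def\hi{\operatorname{hi}}
\def\lo{\operatorname{lo}}

\title{Exact Distance Oracles for Unweighted Planar Graphs\\ Cannot Have Near-Linear Space and Constant Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an exact distance oracle with constant query time for undirected, unweighted $n$-vertex planar graphs needs $n^{1+\Omega(1)}$ space. More precisely, space $n^{1+\varepsilon}$ forces query time $\Omega(\log(1/\varepsilon))$, and space $n\polylog n$ forces query time $\Omega(\log\log n)$. The bound is unconditional and holds for randomized oracles in the cell-probe model. It applies even if the graph has maximum degree three and one query vertex lies on a fixed face. For such queries we give an oracle that matches the lower bound, up to a constant factor, from near-linear to quadratic space.
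\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{distance oracle} stores an $n$-vertex graph so that the distance between two given vertices can be reported quickly. The best one could ask for is linear space and constant query time. For general sparse graphs this is impossible, as shown by Sommer, Verbin and Yu~\cite{SVY09}. Their proof uses expanders of high girth and says nothing about planar graphs.

For planar graphs, upper bounds have moved steadily towards this goal. Building on Cabello's use of Voronoi diagrams~\cite{Cabello19}, Cohen-Addad, Dahlgaard and Wulff-Nilsen~\cite{CDW17} obtained logarithmic query time in $O(n^{5/3})$ space. Later work~\cite{GMWW18,LP21,CGL23} reached $n^{1+o(1)}$ space with $\log^{2+o(1)}n$ query time, and Mozes and Prigan~\cite{MP26} construct such an oracle in $n^{1+o(1)}$ time. Constant query time in truly subquadratic space was first achieved by Fredslund-Hansen, Mozes and Wulff-Nilsen~\cite{FMW21}, for undirected unweighted planar graphs. Their oracle rests on the bound of Li and Parter~\cite{LiP19} on the number of distance patterns of a face. Its size is $O(n^{5/3+\varepsilon})$, which drops to $O(n^{3/2+\varepsilon})$ with the tight pattern bound of~\cite{FMW26}.

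The authors of~\cite{FMW21} call linear space with constant query time the ``holy grail'', and point out that no known lower bound excludes it. Two closely related problems on planar graphs do attain it: reachability~\cite{HRT15}, and $(1+\varepsilon)$-approximate undirected distances for fixed $\varepsilon$~\cite{LW21}. Lower bounds are known for distance labels~\cite{GPPR04}, for metric compression~\cite{AGMW18} and, conditionally, for dynamic oracles~\cite{AD16}. None of these limits the query time of a static oracle that has room to store the graph.

\paragraph{Our results and techniques.}
We show that the holy grail does not exist, even for undirected unweighted planar graphs.

\begin{Thm}\label{thm:lower}
Let $S\ge n$ and $w\ge\log n$. Suppose that an oracle stores every undirected unweighted $n$-vertex planar graph in $S$ cells of $w$ bits, and reports each distance correctly with probability at least $2/3$ after reading at most $T$ cells. Then
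\[
T=\Omega\left(\log\frac{\log n}{\log (Sw/n)}\right).
\]
This holds even for graphs of maximum degree $3$ and for queries with one vertex on the outer face.
\end{Thm}

Equivalently, query time $T$ requires $n^{1+2^{-O(T)}}$ bits. With words of $\Theta(\log n)$ bits, the query time is $\Omega(\log\log n)$ for every space bound up to $n2^{(\log n)^{0.99}}$.

Queries with one vertex on a fixed face form the \emph{multiple-source shortest paths} problem, on which all the Voronoi-based oracles rely. For this problem Theorem~\ref{thm:lower} is tight.

\begin{Thm}\label{thm:upper}
There is a constant $c$ with the following property. Let $G$ be a connected undirected unweighted $n$-vertex plane graph, let $f$ be a face of $G$, and let $n\log^c n\le S\le n^2$. There is a data structure of $O(S)$ words that reports the distance between any vertex of $f$ and any vertex of $G$ in worst-case time
\[
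O\left(1+\log\frac{\log n}{\log(S/n)}\right).
\]
\end{Thm}

The optimal time for these queries is therefore $\Theta(\log\log n)$ in near-linear space and $\Theta(\log(1/\varepsilon))$ in space $n^{1+\varepsilon}$. For comparison, Klein's structure~\cite{Klein05} has $O(n\log n)$ space and $O(\log n)$ query time, which Das et al.~\cite{DKPW22} refined to $O(\log|f|)$. Long and Pettie~\cite{LP21} obtain $O(\kappa n^{1+1/\kappa})$ space and $O(\kappa\log\log n)$ query time. These structures also handle weights and directions, which ours does not.

The lower bound starts from a problem without any geometry. There is a tree of height $L=\Theta(\log\log n)$ whose nodes hold tables of random bits. The tables get larger towards the root, but the total size of a level gets smaller. A query consists of a key and a leaf, and asks for the bit indexed by a prefix of the key in each table above that leaf. We show that $\Omega(L)$ probes are needed. We use cell sampling~\cite{Siegel04,PTW10,Larsen12}, but it does not apply directly, because at every level the memory is far larger than the tables. Instead we give each probe a scale, according to how often its cell is read by queries with the same leaf. Each probe can be charged for only $O(1)$ levels. At an uncharged level, the frequently read cells can be written down and the remaining ones sampled, and this compresses the random tables. The layered problem is in the spirit of P\u{a}tra\c{s}cu's butterfly reductions~\cite{Patrascu11}. Writing down frequently read cells is an idea from P\u{a}tra\c{s}cu and Thorup~\cite{PT06}, whose tradeoff for predecessor search has the same form as ours.

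We then realize this problem by distances. Storing a bit in the length of a path is standard~\cite{GPPR04,AD16,AGMW18}. The difficulty is to deliver the key to all $t$ children of a node. A key is represented by a terminal that is closer to the source than the competing terminals, by some margin. If the margin had to grow by a factor $t$ from the children to the parent, then the paths at the root would have length about $n$, and an unweighted graph cannot pay for many such paths. In Section~\ref{sec:distributors} we place the children on a two-dimensional lattice and measure lengths in a polygonal norm, in which geodesics can avoid the children at no cost. The margin then grows only by a factor $t^{4/5}$. Section~\ref{sec:lower} completes the proof of Theorem~\ref{thm:lower}.

The oracle of Section~\ref{sec:upper} passes through $O(\log\log n)$ nested regions and spends constant time on each, as does the oracle of~\cite{FMW21}. That paper identifies an obstacle: small separators need a triangulated graph, and triangulating destroys the unweighted metric. We use a triangulation that distorts distances only polynomially. The boundary of each region then consists of few groups of nearby vertices, and this saves enough space for constant-time lookups.

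\section{Preliminaries}\label{sec:prelim}

Graphs are simple and undirected. We write $d_H(u,v)$ for the distance in $H$, and omit the subscript for the input graph $G$. Logarithms are binary, and $n$ is larger than a suitable constant.

\paragraph{Models.}
In the \emph{cell-probe model}, a graph on the vertex set $\{1,\dots,n\}$ is mapped to $S$ cells of $w$ bits. The query algorithm reads cells adaptively, and all other computation is free. Preprocessing and query may share a random string. Our upper bound is for the word RAM with $w=\Theta(\log n)$. Its dictionaries use perfect hashing~\cite{FKS84}, with linear space and constant worst-case lookup time.

\paragraph{Faces and holes.}
We use the following consequence of the Jordan curve theorem. If distinct vertices $s_1,s_2,s_3,s_4$ occur in this order on a facial walk, then every $s_1$-to-$s_3$ path meets every $s_2$-to-$s_4$ path.

A \emph{division} of a plane graph is a collection of edge-induced subgraphs, called \emph{regions}, that cover all edges. A \emph{boundary vertex} is one that lies in several regions. Any other vertex has all its edges in its unique region. The faces of a region that are not faces of the whole graph are its \emph{holes}.

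\paragraph{Recursive $r$-divisions.}
The next result is needed only in Section~\ref{sec:upper}.

\begin{Lem}[Klein, Mozes and Sommer~\cite{KMS13}]\label{lem:division}
Let $G^+$ be a biconnected triangulated plane graph with $N$ vertices. Let $r_1<\dots<r_h$ grow at least exponentially, with $r_1$ above a suitable constant and $r_h$ the first term that is at least $N$. There is a tree of regions, with root $G^+$ at level $h$, such that:
\begin{enumerate}
\item Level $i$ is a division into $O(1+N/r_i)$ connected regions of at most $r_i$ vertices each.
\item A level-$i$ region has $O(1)$ holes. They have $O(\sqrt{r_i})$ vertices in total, and these include all boundary vertices of the region.
\item A level-$(i+1)$ region is the union of its $O(r_{i+1}/r_i)$ children.\footnote{This is the count of regions in~\cite{KMS13}, applied to a subtree of their recursion.}
\end{enumerate}
\end{Lem}

\section{Distributors}\label{sec:distributors}

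A distributor passes a key $x\in\{1,\dots,K\}$ from the outer face to $t$ places at once.

\begin{Def}[Distributor]
Take a closed disk and remove the interiors of $t$ disjoint disks, called \emph{sockets}. A \emph{$(K,t,\Gamma,D)$-distributor} is a graph $H$ of maximum degree $3$, with positive integer edge lengths, drawn without crossings in what remains. It has \emph{inputs} $a_1,\dots,a_K$ in this order on the outer circle, and \emph{outputs} $b_{c,1},\dots,b_{c,K}$ in this order around each socket $c$. Inputs and outputs have degree one. For every socket $c$ and all $x\ne z$,
\[
d_H(a_x,b_{c,x})\le D
\qquad\text{and}\qquad
d_H(a_x,b_{c,z})\ge d_H(a_x,b_{c,x})+\Gamma .
\]
\end{Def}

What matters in the next lemma is that $D/\Gamma=t^{3/4}$ is polynomially smaller than $t$.

\begin{Lem}\label{lem:distributor}
For every sufficiently large integer $K$ and every integer $\Gamma\ge K^{43}$, there is a $(K,t,\Gamma,D)$-distributor with $t=K^{20}$, $D=K^{15}\Gamma$ and total edge length at most $tKD$.
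\end{Lem}

\begin{proof}
\emph{The norm.} For $1\le x\le K$ define the linear function $\varphi_x(\alpha,\beta)=(K^2-x^2)\alpha+x\beta$ on $\mathbb R^2$, and let $\|P\|=\max_x|\varphi_x(P)|$. We have
\begin{equation}\label{eq:slope}
\varphi_x(1,\sigma)=K^2+\sigma^2/4-(x-\sigma/2)^2 .
\end{equation}
For $1\le\sigma\le 2K+1$ these values lie in $(0,4K^2]$. If $|\sigma-2x|\le1$, then $\varphi_x(1,\sigma)$ is the largest of them. So along a rightward segment with slope in $[2x-1,2x+1]$, the length in this norm equals the increase of $\varphi_x$.

\emph{The routes.} Put $m=K^{10}$ and $M=3Km$. The sockets will be centered at the $t=m^2$ points of $\{1,\dots,m\}^2$. For each such point $c=(p,q)$ and each $x$, the \emph{route} from $a_x$ to $c$ is the polygonal path
\[
a_x=(-M,-2xM)\ \to\ (0,\;q+\tfrac12-2xp)\ \to\ (p-1,\;q+\tfrac12-2x)\ \to\ (p,q).
\]
The first segment has slope within $1$ of $2x$, because $|q+\frac12-2xp|\le M$. The second has slope $2x$, and is a single point if $p=1$. The third has slope $2x-\frac12$. The length of the route is therefore
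\[
\varphi_x(c-a_x)\le 4K^2(M+m)\le16K^3m .
\]

Let $\eta=1/(10K)$. We claim that the box $[p-\eta,p+\eta]\times[q-\frac14,q+\frac14]$ meets only the $K$ third segments that end at $c$. First segments have abscissas at most $0$ and miss the box. Any other segment that meets the box contains a point of abscissa $p$, since its endpoints have integer abscissas. The ordinate of this point differs from $q$ by at most $\frac14+2K\eta<\frac12$. But at integer abscissas, second and third segments have ordinates in $\mathbb Z+\frac12$, except at the right end of a third segment, which is a lattice point. This proves the claim. The $K$ segments ending at $c$ have distinct slopes, and they stay in the box over $[p-\eta,p]$.

\emph{The graph.} Take the union of all routes, with a vertex at every endpoint and every crossing of segments. Measure edges in the norm. At each center $c$, detach the $K$ incident edges from one another, keeping their lengths, and call their ends $b_{c,1},\dots,b_{c,K}$. They can be drawn in this order around a small socket. By the claim, each of these edges has horizontal extent at least $\eta$.

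Next, replace each vertex of degree above $3$ by a path of zero-length edges, respecting the embedding, so that all degrees are at most $3$. Move each input to the end of a new zero-length pendant edge. The inputs are on the outer face in order, since they were the leftmost points of the drawing. There were at most $3Kt$ segments, so the graph has $O(K^2t^2)=O(K^{42})$ edges, which is at most $\Gamma$.

Consider a path from $a_x$ to $b_{c,z}$ with $z\ne x$. Each edge is at least as long as the increase of $\varphi_x$ along it. The last edge has slope $2z-\frac12$, so by~\eqref{eq:slope} its length exceeds that increase by at least
\[
\eta\left((x-z+\tfrac14)^2-\tfrac1{16}\right)\ge\frac\eta2=\frac1{20K}.
\]
Hence the path has length at least $\varphi_x(c-a_x)+1/(20K)$.

\emph{Integer lengths.} Replace each length $\ell$ by $\lfloor 40K\Gamma\ell\rfloor+1$, and call the result $H$. Since there are at most $\Gamma$ edges,
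\[
d_H(a_x,b_{c,x})\le 40K\Gamma\varphi_x(c-a_x)+\Gamma,
\qquad
d_H(a_x,b_{c,z})\ge 40K\Gamma\varphi_x(c-a_x)+2\Gamma .
\]
The first quantity is at most $640K^{14}\Gamma+\Gamma\le D$. Every edge whose length was positive lies on one of the $tK$ routes, so the total length is at most $tK\cdot640K^{14}\Gamma+\Gamma\le tKD$.
\end{proof}

\section{$\Omega(\log\log n)$ query time lower bound}\label{sec:lower}

Let $\lambda=\log(Sw/n)$, so that $\lambda\ge\log\log n$. We may assume that $(\log n)/\lambda$ exceeds a large constant, as otherwise Theorem~\ref{thm:lower} follows from $T\ge1$. In particular $S\le n^2$, and an address takes $O(w)$ bits.

\paragraph{Choosing parameters.}
Start from $\lfloor\log n\rfloor$, repeatedly apply the map $\rho\mapsto\rho-20\lfloor\rho/120\rfloor$, and keep the values that are at least $1000\lambda$. Call them $\rho_0<\rho_1<\dots<\rho_L$. Each step multiplies $\rho$ by $5/6+o(1)$, so
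\[
L=\Theta\left(\log\frac{\log n}{\lambda}\right).
\]
Put $k_0=0$ and $k_j=\lfloor\rho_j/120\rfloor$ for $j\ge1$, and write $r_j=2^{\rho_j}$ and $K_j=2^{k_j}$. Then $n/2<r_L\le n$, and for $1\le j\le L$,
\begin{align}
&r_j=K_j^{20}r_{j-1}, \qquad K_j^{100}\le r_{j-1},\label{eq:p1}\\
&\rho_j\ge1.1\rho_{j-1},\qquad \rho_j\le121k_j,\qquad k_j>k_{j-1},\label{eq:p2}\\
&K_j^{1/8}\ge Sw/n\ge w\ge\log n.\label{eq:p3}
\end{align}

\begin{Def}[Prefix lookup]
Take the tree with root at level $L$ and leaves at level $0$ in which each node of level $j\ge1$ has $K_j^{20}$ children. It has $N_j=r_L/r_j$ nodes at level $j$. An \emph{instance} is a sequence $F=(F_1,\dots,F_L)$ of tables, where $F_j$ holds a bit $F_j(c,z)$ for each level-$(j-1)$ node $c$ and each $z\in\{0,1\}^{k_j}$. A \emph{query} is a pair of a key $x\in\{0,1\}^{k_L}$ and a leaf $y$. Its answer consists of the $L$ bits
\[
F_j(y_{j-1},\,x|_j),\qquad 1\le j\le L,
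\]
where $y_i$ is the level-$i$ ancestor of $y$, and $x|_j$ is the prefix of $x$ of length $k_j$.
\end{Def}

\paragraph{The graph.}
One distance query answers one prefix lookup query.

\begin{Lem}\label{lem:graph}
For every instance $F$ there is a connected unweighted $n$-vertex plane graph $G_F$ of maximum degree $3$, with a vertex $a_x$ on the outer face for each key $x$ and a vertex $y$ for each leaf, such that
\[
d_{G_F}(a_x,y)=\Delta(x,y)+\sum_{j=1}^L2^{j-1}F_j(y_{j-1},x|_j).
\]
Neither $\Delta$ nor the names of these vertices depend on $F$.
\end{Lem}

\begin{proof}
Let $\Gamma_1=\lceil r_0^{4/5}\rceil$, $D_j=K_j^{15}\Gamma_j$ and $\Gamma_{j+1}=K_jD_j$. By~\eqref{eq:p1},
\[
K_j^{80}\le r_{j-1}^{4/5}\le\Gamma_j\le2r_{j-1}^{4/5},
\]
and clearly $\Gamma_j\ge2^j$. Let $H_j$ be the $(K_j,K_j^{20},\Gamma_j,D_j)$-distributor of Lemma~\ref{lem:distributor}, with its keys renamed as the strings of $\{0,1\}^{k_j}$ in lexicographic order.

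For each node $\nu$ of level $j$ we build a connected plane graph $G_\nu$ with integer lengths and with $K_j$ inputs in order on its outer face. For a leaf, $G_\nu$ is a single vertex, which is also its input. For $j\ge1$, start with a copy of $H_j$, whose inputs become those of $G_\nu$, and identify its sockets with the children of $\nu$. In socket $c$ draw $G_c$, reflected if necessary. At each input $a_{z'}$ of $G_c$, root a complete binary tree of depth $k_j-k_{j-1}$ with unit edges. Label its leaves, in order, by the strings $z\in\{0,1\}^{k_j}$ that extend $z'$. Join the leaf labeled $z$ to $b_{c,z}$ by a \emph{table edge} of length $D_j+2^{j-1}F_j(c,z)$. The extensions of $z'$ are consecutive, so no edges cross. All degrees are at most $3$.

We prove two statements by induction on $j$, for every leaf $y$ below $\nu$. First, the distances in $G_\nu$ from the inputs to $y$ differ by at most $\Gamma_{j+1}/2$. This is trivial for $j=0$. Second, if $j\ge1$ and $c=y_{j-1}$, then for all $x\in\{0,1\}^{k_j}$,
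\begin{equation}\label{eq:rec}
d_{G_\nu}(a_x,y)=d_{H_j}(a_x,b_{c,x})+\psi(x),
\end{equation}
where
\[
\psi(z)=D_j+2^{j-1}F_j(c,z)+(k_j-k_{j-1})+d_{G_c}(a_{z|_{j-1}},y).
\]
By induction, the values of $\psi$ differ by at most $2^{j-1}+\Gamma_j/2\le\Gamma_j$.

The right side of~\eqref{eq:rec} is the length of a path. Conversely, take any simple path from $a_x$ to $y$. Its last level-$j$ table edge enters socket $c$ from some output $b_{c,z}$. It then climbs a binary tree to $a_{z|_{j-1}}$ and remains in $G_c$. So the part after $b_{c,z}$ has length at least $\psi(z)$. The part before $b_{c,z}$ either lies in $H_j$, or contains two level-$j$ table edges and has length at least $2D_j\ge d_{H_j}(a_x,b_{c,x})+\Gamma_j$. In both cases its length is at least $d_{H_j}(a_x,b_{c,x})$, and at least $\Gamma_j$ more if $z\ne x$. This proves~\eqref{eq:rec}. It follows that the distances from the inputs to $y$ differ by at most $D_j+\Gamma_j\le\Gamma_{j+1}/2$, which completes the induction. Unrolling~\eqref{eq:rec} from the root gives the formula of the lemma.

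It remains to count vertices. The distributors, table edges and binary trees of level $j$ have total length at most
\[
N_{j-1}(K_jD_j+2K_jD_j+2K_j)\le10N_{j-1}K_j^{16}r_{j-1}^{4/5}\le 10r_L/K_j^4,
\]
using~\eqref{eq:p1}. The sum over $j$ is $o(n)$. Subdivide the graph of the root into unit edges, and attach a path to one input to bring the number of vertices to $n$.
\end{proof}

\paragraph{Finding an uncharged level.}
Take an oracle as in Theorem~\ref{thm:lower}. A majority vote among $O(1)$ independent copies reduces its error to $1/200$. By Lemma~\ref{lem:graph} this solves prefix lookup with $O(S)$ cells and $T'=O(T)$ probes. Fix the random string so that the error is at most $1/200$ for a uniform instance and a uniform query. Call $F$ \emph{accurate} if at most $1/100$ of its queries are answered wrongly. At least half of the instances are accurate. We assume that
\begin{equation}\label{eq:assume}
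T'\le L/10^6
\end{equation}
and derive a contradiction.

Fix $F$. For a leaf $y$ and a cell $e$, let $\mu_y(e)$ be the fraction of keys $x$ such that the query $(x,y)$ reads $e$. Note that $\sum_e\mu_y(e)\le T'$.

\begin{Def}[Good query]
A cell $e$ is \emph{$j$-popular} for $y$ if $\mu_y(e)\ge K_j^{-1/2}$, and \emph{$j$-rare} otherwise. Let $e_1,e_2,\dots$ be the $j$-rare cells read by a query $(x,y)$, in order of nonincreasing $\mu_y$. The query is \emph{$j$-good} if $\mu_y(e_i)\le r_j^{-2i}$ for all $i$.
\end{Def}

\begin{Lem}\label{lem:level}
For every $F$ there is a level $j\ge 1$ such that at least $99/100$ of the queries are $j$-good.
\end{Lem}

\begin{proof}
Fix a query $(x,y)$, and let $\theta(e)=\log(1/\mu_y(e))$ for each cell $e$ that it reads. Let $e$ pay $\rho_j/\theta(e)$ to every level $j$ at which it is rare. At such a level $\rho_j\le121k_j<242\,\theta(e)$. By~\eqref{eq:p2} the $\rho_j$ grow geometrically, so $e$ pays at most $242\cdot11=2662$ in total.

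If the query is not $j$-good, then for some $i$ it reads $i$ cells that are $j$-rare and have $\theta(e)<2i\rho_j$. Level $j$ then receives more than $1/2$. Hence the query fails to be good at no more than $5324\,T'\le L/100$ levels. Averaging over queries and levels proves the lemma.
\end{proof}

\paragraph{Compressing a table.}
Let $I_j=N_{j-1}K_j$ be the number of entries of $F_j$.

\begin{Lem}\label{lem:compress}
There is a decoding procedure with the following property. For every accurate $F$ there are a level $j$ and a message of $O(I_j/K_j^{1/4})$ bits from which the procedure produces a table that agrees with $F_j$ in at least $3/4$ of the entries.
\end{Lem}

\begin{proof}
Take $j$ from Lemma~\ref{lem:level}. Call a query \emph{usable} if it is $j$-good and answered correctly. At most $1/50$ of the queries are unusable. Below each level-$(j-1)$ node $c$, choose a leaf $y(c)$ with the fewest unusable queries. Assign to the entry $(c,z)$ the set $Q_{c,z}$ of queries $(x,y(c))$ with $x|_j=z$. Each of them asks for $F_j(c,z)$. Let $\epsilon_{c,z}$ be the fraction of $Q_{c,z}$ that is unusable. The average of $\epsilon_{c,z}$ over all entries is at most $1/50$.

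\emph{The message.} Let $Z$ contain each cell independently with probability $p=1/r_{j-1}$. The message consists of $j$, the leaves $y(c)$, the list of $j$-popular cells of each $y(c)$, and the set $Z$. Cells are given with their addresses and contents. A leaf has at most $T'K_j^{1/2}$ popular cells, and $T'\le L\le\log n$. So if $|Z|$ is at most twice its expectation, then by~\eqref{eq:p3} the length of the message is
\[
O\left(N_{j-1}\log n+N_{j-1}T'K_j^{1/2}w+pSw\right)=O\left(N_{j-1}K_j^{3/4}\right).
\]

\emph{The decoder.} Fix an entry $(c,z)$, and write $Q=Q_{c,z}$ and $\epsilon=\epsilon_{c,z}$. For $q\in Q$ let $U(q)$ be the set of $j$-rare cells that $q$ reads. Give $q$ the weight
\[
W(q)=\begin{cases}p^{-|U(q)|}&\text{if }U(q)\subseteq Z,\\0&\text{otherwise.}\end{cases}
\]
The decoder simulates each $q\in Q$. If $q$ asks for a cell that is neither popular for $y(c)$ nor in $Z$, then $W(q)=0$. Otherwise the simulation finishes, and the decoder learns $W(q)$ and the bit that $q$ reports for $F_j(c,z)$. It outputs the weighted majority of these bits.

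\emph{The error.} Let $A$ and $B$ be the total weights of the usable and the unusable queries of $Q$, each divided by $|Q|$. The output is correct if $A>B$. Every $W(q)$ has mean $1$, so $\mathbb E A=1-\epsilon$ and $\mathbb E B=\epsilon$.

Let $q$ be usable, with rare cells $e_1,e_2,\dots$ ordered as in the definition, and let $q'\in Q$. If $U(q)\cap U(q')$ has $s\ge1$ elements, it contains some $e_i$ with $i\ge s$. Therefore
\[
\operatorname{Cov}(W(q),W(q'))=p^{-|U(q)\cap U(q')|}-1\le\sum_{i\,:\,e_i\in U(q')}p^{-i}.
\]
The set $Q$ is a $1/K_j$ fraction of the queries with leaf $y(c)$. Hence $e_i$ is read by at most a fraction $K_j\mu_{y(c)}(e_i)\le K_jr_j^{-2i}$ of $Q$. Summing over $q$ and $q'$ gives
\[
\operatorname{Var}A\le\sum_{i\ge1}p^{-i}K_jr_j^{-2i}\le 2K_j/r_j=o(1).
\]
If $\epsilon\le1/4$, then $\Pr[A\le1/2]=o(1)$ by Chebyshev's inequality, and $\Pr[B\ge1/2]\le2\epsilon$ by Markov's inequality. So, whatever the value of $\epsilon$, the entry is decoded wrongly with probability at most $4\epsilon+o(1)$.

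The expected fraction of wrong entries is thus at most $0.08+o(1)\le0.1$, and the fraction exceeds $1/4$ with probability at most $0.4$. The size of $Z$ exceeds twice its expectation with probability at most $1/2$. Some choice of $Z$ avoids both events.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Hoeffding's inequality, a fixed table agrees with a uniformly random $F_j$ in at least $3/4$ of the entries with probability at most $\exp(-I_j/8)$. There are $2^{o(I_j)}$ messages for level $j$. By Lemma~\ref{lem:compress}, the fraction of accurate instances is at most
\[
\sum_{j=1}^L2^{o(I_j)}\exp(-I_j/8)=o(1),
\]
since $I_j\ge K_j\ge\log^8n$. But this fraction is at least $1/2$. So~\eqref{eq:assume} is false, and $T=\Omega(L)$.
\end{proof}

\section{$O(\log\log n)$ query time oracle for a face}\label{sec:upper}

Let $G$ be a connected unweighted plane graph. Let $s_0,\dots,s_{k-1}$ be distinct vertices of a face, called \emph{sources}, in order of first appearance on the facial walk. A function on $\{0,\dots,k-1\}$ has $p$ \emph{pieces} if its domain splits into $p$ intervals on which it is constant. The oracle stores two kinds of such functions. The next lemma is a form of the non-crossing property behind the multiple-source algorithms of~\cite{Klein05,EK13}.

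\begin{Lem}\label{lem:pieces}
(a) For vertices $u,y$, the function $x\mapsto d(s_x,u)-d(s_x,y)$ has $O(1+d(u,y))$ pieces.

(b) Let $y\in X\subseteq V(G)$, and fix a shortest path tree rooted at $y$. Let $\hub_{y,X}(x)$ be the first vertex of $X$ on the tree path from $s_x$ to $y$. Then $\hub_{y,X}$ has fewer than $2|X|$ pieces.
\end{Lem}

\begin{proof}
(a) Let $g(v)=d(v,u)-d(v,y)$. By the triangle inequality, $g$ does not decrease along a shortest path towards $y$, and does not increase along one towards $u$. So for each $\tau$, the sets $\{g\ge\tau\}$ and $\{g<\tau\}$ induce connected subgraphs. Four sources cannot alternate between them, so the sequence $g(s_x)$ crosses the threshold $\tau$ at most twice. The values of $g$ are integers of absolute value at most $d(u,y)$.

(b) The vertices with a given first vertex of $X$ form a subtree, and these subtrees are disjoint. So the sequence of hubs has no subsequence $a,b,a,b$ with $a\ne b$. Such a sequence over $|X|$ symbols has at most $2|X|-1$ runs, by the standard bound for Davenport--Schinzel sequences of order two.
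\end{proof}

\begin{Lem}[Triangulation with polynomial distortion]\label{lem:triangulate}
A connected plane graph $G$ with $n\ge3$ vertices is a subgraph of a biconnected triangulated plane graph $G^+$ with $O(n)$ vertices such that $d_G(u,v)=O(d_{G^+}(u,v)^3)$ for all $u,v\in V(G)$.
\end{Lem}

\begin{proof}
We fill each face with concentric rings. Let $v_0,\dots,v_{\ell-1}$ be the facial walk, so $\ell\ge3$. For $j\ge1$ let $g_j=4^{\lfloor\log j\rfloor}$. Then $j^2/4<g_j\le j^2$ and $g_{j+1}/g_j\in\{1,4\}$. Ring $j$ is a cycle with a new vertex $(j,p)$ for each multiple $p$ of $g_j$ in $\{0,\dots,\ell-1\}$. We add rings as long as they have at least three vertices. Join $(j,p)$ to $(j-1,p)$, where $(0,p)$ means $v_p$. The rings have $\sum_jO(\ell/j^2)=O(\ell)$ vertices. Every face is now a simple cycle of length at most $8$. Put a new vertex in each face and join it to that cycle. The result $G^+$ is a simple triangulation, and hence biconnected.

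Give $(j,p)$ \emph{depth} $j$ and \emph{anchor} $v_p$. A vertex added in the last step copies the depth and anchor of one of its neighbors. Along an edge that leaves a vertex of depth $j$, the depth changes by at most one and the anchor moves a distance $O((j+1)^2)$ in $G$. A path of length $d$ between vertices of $G$ stays at depth at most $d$, so its ends are at distance $O(d^3)$ in $G$.
\end{proof}

\paragraph{Preprocessing.}
Let $r_1\le n$ be a parameter, larger than a suitable constant, and let $r_{i+1}=r_i^{21/20}$. Apply Lemma~\ref{lem:division} to $G^+$. The number of levels is
\[
h=O\left(1+\log\frac{\log n}{\log r_1}\right),
\]
so $2^h\le\polylog n$. Let $\partial R$ be the set of boundary vertices of a region $R$ that belong to $G$. For the root it is empty.

Let $R$ be a region of level $i<h$. For each hole, cut an Euler tour of a spanning tree of its boundary into $O(r_i^{2/5})$ walks of length at most $r_i^{1/10}$. From each walk that meets $\partial R$ pick one vertex of $\partial R$. Call these vertices the \emph{portals} of $R$. By Lemma~\ref{lem:triangulate}, every $u\in\partial R$ has a portal $y_R(u)$ at distance $O(r_i^{3/10})$ in $G$.

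We also add a level $0$. A level-$1$ region gets a child $\{v\}$ for each of its vertices $v\in V(G)$, with $\partial\{v\}=\{v\}$ and with $v$ as its portal. For a region $R$ of level at least $1$, let $X(R)$ be the union of $\partial R'$ over its children $R'$. Then $\partial R\subseteq X(R)\subseteq V(R)$. With $R$ we store the following, for each child $R'$:
\begin{enumerate}
\item For each $u\in\partial R'$, the portal $y=y_{R'}(u)$ and the function $x\mapsto d(s_x,u)-d(s_x,y)$.
\item For each portal $y$ of $R'$, the function $\hub_{y,X(R)}$. With each value $z$ we keep $d(z,y)$ and a bit telling whether $z\in\partial R$.
\end{enumerate}

\paragraph{Space analysis.}
If $R$ has level $i+1\ge2$, then it has $O(r_i^{1/20})$ children and $|X(R)|=O(r_i^{11/20})$. By Lemma~\ref{lem:pieces}, each child accounts for
\[
O\left(r_i^{1/2}r_i^{3/10}+r_i^{2/5}r_i^{11/20}\right)=O\left(r_i^{19/20}\right)
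\]
pieces. This is $O(r_i)$ pieces for $R$, and $O(n/r_i^{1/20})$ for all of level $i+1$. At level $1$ there are $O(r_1^2)$ pieces per region and $O(nr_1)$ in all.

A separate predecessor search at each level would be too slow. Instead, we perform one step of a van Emde Boas search~\cite{vEB77} per level.

\begin{Lem}\label{lem:evaluate}
The functions can be stored in $nr_1^2\polylog n$ words so that the following holds. Given $x$ and a root-to-leaf path of regions, after $O(h)$ time every function stored on this path can be evaluated at $x$ in constant time.
\end{Lem}

\begin{proof}
A \emph{cut} of a function is a gap between consecutive arguments at which its value changes. Let $\Phi(R)$ be the set of cuts of all functions stored with $R$ or its descendants. By induction, $|\Phi(R)|\le r_i^3$ at level $i$, since $O(r_1^2)\le r_1^3$ and $O(r_i^{1/20})r_i^3+O(r_i)\le r_{i+1}^3$.

A \emph{context} of a level-$i$ region $R$ is a set $I\subseteq\{0,\dots,k-1\}$ with a nondecreasing map $\kappa$ from $I$ to the integers in $[0,r_i^8)$. We require that no cut in $\Phi(R)$ separates two elements of $I$ with the same image. The root has one context, the identity on $\{0,\dots,k-1\}$.

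From each context $(I,\kappa)$ of a level-$(i+1)$ region we derive two contexts of each child $R$ of level $i\ge1$. Let $q=\lceil r_{i+1}^4\rceil$, and write $\kappa(x)=q\hi(x)+\lo(x)$ with $0\le\hi(x),\lo(x)<q$. Call a value of $\hi$ \emph{split} if two elements of $I$ with this value are separated by a cut in $\Phi(R)$. Since $\hi$ is nondecreasing, each cut splits at most one value. Number the split values $0,1,\dots$ in increasing order, and store this numbering $\pi$ in a dictionary. The two contexts are:
\begin{itemize}
\item the elements of $I$ for which $\hi(x)$ is not split, with the map $\hi$;
\item the other elements of $I$, with the map $x\mapsto q\,\pi(\hi(x))+\lo(x)$.
\end{itemize}
Both maps are nondecreasing, with values below $r_i^3q\le2r_i^{7.2}\le r_i^8$. The first meets the requirement by definition. The second meets it because equal images imply equal values of $\kappa$, and $\Phi(R)$ is contained in the set of the parent. Thus, walking down from the root, we find the context and the image of $x$ in constant time per level.

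A region has at most $2^h$ contexts, and each cut of each function contributes to at most $h$ sets $\Phi(R)$. So the dictionaries take $nr_1\polylog n$ words.

Within a context of a level-$i$ region, a stored function with $p$ pieces depends only on $\kappa(x)$. It extends to a function with at most $p$ pieces on $[0,r_i^8)$. Store this function in a trie of degree $\lceil r_i^{1/21}\rceil$ and depth $168$, expanding a node only if the function is not constant on its range. The trie has size $O(p\,r_i^{1/21})$ and constant lookup time. Since $r_{i+1}^{1/21}=r_i^{1/20}$, the tries take $O(2^hn)$ words at each level above $1$, and $O(2^hnr_1^2)$ words at level $1$.
\end{proof}

\paragraph{Query.}
Let $s=s_x$ and $v$ be given. Take a chain of regions $\{v\}=R_0,R_1,\dots,R_h$, each a child of the next, and apply Lemma~\ref{lem:evaluate}. Start with $u=v$ and $\delta=0$. Before step $i=1,2,\dots$ we have the invariant
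\[
u\in\partial R_{i-1}\qquad\text{and}\qquad d(s,v)=d(s,u)+\delta .
\]
In step $i$, let $y=y_{R_{i-1}}(u)$ and $z=\hub_{y,X(R_i)}(x)$. Add to $\delta$ the difference $d(s,u)-d(s,y)$ from item~1 and the distance $d(z,y)$ from item~2. As $z$ lies on a shortest path from $s$ to $y$, we now have $d(s,v)=d(s,z)+\delta$. If $z\in\partial R_i$, set $u=z$ and continue. Otherwise stop. We stop by step $h$, after $O(h)$ time, and it remains to find $d(s,z)$.

\begin{Lem}\label{lem:finish}
Suppose that the query stops in step $i$ with $z\ne s$. Then $i\ge2$, the vertex $s$ lies in a unique level-$(i-1)$ region $B$, we have $z\in\partial B$, and $d(s,z)=d_{G\cap B}(s,z)$.
\end{Lem}

\begin{proof}
The tree path from $s$ to $z$ is a shortest path, and it meets $X(R_i)$ only in $z$. Since $\partial R_i\subseteq X(R_i)$ and $z\notin\partial R_i$, it avoids $\partial R_i$. It ends in $R_i$, so it lies entirely in $R_i$. Hence $s\in V(R_i)\setminus X(R_i)$. This is impossible for $i=1$. For $i\ge2$ it makes $s$ a non-boundary vertex of a child $B$. The path stays in $B$ until it first meets a boundary vertex of level $i-1$, and that vertex is $z$.
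\end{proof}

If there are few sources, we can simply store these last distances. Each source needs $\sum_{i<h}O(\sqrt{r_i})=O(\sqrt n)$ of them. This gives a \emph{basic oracle} for $k$ sources on a face, with $O(h)$ query time and size
\begin{equation}\label{eq:basic}
nr_1^2\polylog n+O(k\sqrt n).
\end{equation}

For a long face we exchange the roles of $s$ and $z$. Consider a region $B$ of level $1\le i<h$, a hole of $B$, and a connected component of $G\cap B$. The vertices of $\partial B$ on this hole and in this component lie on one face of the component. Build a basic oracle for the component, with these vertices as sources and with the same parameter $r_1$. If the component has fewer than $r_1$ vertices, store its distance matrix instead. By Lemma~\ref{lem:finish}, one query to one of these structures returns $d(s,z)$, in $O(h)$ time. A dictionary indexed by $(B,z)$ tells us which one.

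The region $B$ has at most $r_i$ vertices, $O(1)$ holes and $O(\sqrt{r_i})$ boundary vertices. By~\eqref{eq:basic}, its structures take $r_ir_1^2\polylog n$ words together. Summing over all regions and levels gives $nr_1^2\polylog n$.

\paragraph{Choosing parameters.}
Let the sources be all vertices of $f$, and let $r_1=(S/n)^{1/4}$. The size is $n\sqrt{S/n}\polylog n$, which is $O(S)$ when $S\ge n\log^cn$ for a large enough constant $c$. The query time is $O(h)=O(1+\log(\log n/\log(S/n)))$. This proves Theorem~\ref{thm:upper}.

\medskip
We close by noting what is left open. We have matched Theorem~\ref{thm:lower} only when one query vertex lies on a fixed face. We do not know whether $O(\log\log n)$ time in near-linear space is possible for arbitrary pairs of vertices of an unweighted planar graph.

\begin{thebibliography}{99}\small
\bibitem{AD16} A.~Abboud and S.~Dahlgaard. Popular conjectures as a barrier for dynamic planar graph algorithms. In \emph{FOCS}, 2016.
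\bibitem{AGMW18} A.~Abboud, P.~Gawrychowski, S.~Mozes, and O.~Weimann. Near-optimal compression for the planar graph metric. In \emph{SODA}, 2018.
\bibitem{Cabello19} S.~Cabello. Subquadratic algorithms for the diameter and the sum of pairwise distances in planar graphs. \emph{ACM Trans. Algorithms}, 15(2), 2019.
\bibitem{CGL23} P.~Charalampopoulos, P.~Gawrychowski, Y.~Long, S.~Mozes, S.~Pettie, O.~Weimann, and C.~Wulff-Nilsen. Almost optimal exact distance oracles for planar graphs. \emph{J. ACM}, 70(2), 2023.
\bibitem{CDW17} V.~Cohen-Addad, S.~Dahlgaard, and C.~Wulff-Nilsen. Fast and compact exact distance oracle for planar graphs. In \emph{FOCS}, 2017.
\bibitem{DKPW22} D.~Das, E.~Kipouridis, M.~Probst Gutenberg, and C.~Wulff-Nilsen. A simple algorithm for multiple-source shortest paths in planar digraphs. In \emph{SOSA}, 2022.
\bibitem{EK13} D.~Eisenstat and P.~N. Klein. Linear-time algorithms for max flow and multiple-source shortest paths in unit-weight planar graphs. In \emph{STOC}, 2013.
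\bibitem{FKS84} M.~L. Fredman, J.~Koml\'os, and E.~Szemer\'edi. Storing a sparse table with $O(1)$ worst case access time. \emph{J. ACM}, 31(3), 1984.
\bibitem{FMW26} V.~Fredslund-Hansen, S.~Mozes, and O.~Weimann. A tight bound for facial distance patterns in planar graphs. arXiv:2608.07187, 2026.
\bibitem{FMW21} V.~Fredslund-Hansen, S.~Mozes, and C.~Wulff-Nilsen. Truly subquadratic exact distance oracles with constant query time for planar graphs. In \emph{ISAAC}, 2021. arXiv:2009.14716.
\bibitem{GPPR04} C.~Gavoille, D.~Peleg, S.~P\'erennes, and R.~Raz. Distance labeling in graphs. \emph{J. Algorithms}, 53(1), 2004.
\bibitem{GMWW18} P.~Gawrychowski, S.~Mozes, O.~Weimann, and C.~Wulff-Nilsen. Better tradeoffs for exact distance oracles in planar graphs. In \emph{SODA}, 2018.
\bibitem{HRT15} J.~Holm, E.~Rotenberg, and M.~Thorup. Planar reachability in linear space and constant time. In \emph{FOCS}, 2015.
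\bibitem{Klein05} P.~N. Klein. Multiple-source shortest paths in planar graphs. In \emph{SODA}, 2005.
\bibitem{KMS13} P.~N. Klein, S.~Mozes, and C.~Sommer. Structured recursive separator decompositions for planar graphs in linear time. In \emph{STOC}, 2013. arXiv:1208.2223.
\bibitem{Larsen12} K.~G. Larsen. Higher cell probe lower bounds for evaluating polynomials. In \emph{FOCS}, 2012.
\bibitem{LW21} H.~Le and C.~Wulff-Nilsen. Optimal approximate distance oracle for planar graphs. In \emph{FOCS}, 2021.
\bibitem{LiP19} J.~Li and M.~Parter. Planar diameter via metric compression. In \emph{STOC}, 2019.
\bibitem{LP21} Y.~Long and S.~Pettie. Planar distance oracles with better time-space tradeoffs. In \emph{SODA}, 2021.
\bibitem{MP26} S.~Mozes and D.~Prigan. Distances in planar graphs are almost for free! arXiv:2603.26313, 2026.
\bibitem{PTW10} R.~Panigrahy, K.~Talwar, and U.~Wieder. Lower bounds on near neighbor search via metric expansion. In \emph{FOCS}, 2010.
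\bibitem{Patrascu11} M.~P\u{a}tra\c{s}cu. Unifying the landscape of cell-probe lower bounds. \emph{SIAM J. Comput.}, 40(3), 2011.
\bibitem{PT06} M.~P\u{a}tra\c{s}cu and M.~Thorup. Time-space trade-offs for predecessor search. In \emph{STOC}, 2006.
\bibitem{Siegel04} A.~Siegel. On universal classes of extremely random constant-time hash functions. \emph{SIAM J. Comput.}, 33(3), 2004.
\bibitem{SVY09} C.~Sommer, E.~Verbin, and W.~Yu. Distance oracles for sparse graphs. In \emph{FOCS}, 2009.
\bibitem{vEB77} P.~van Emde Boas. Preserving order in a forest in less than logarithmic time and linear space. \emph{Inf. Process. Lett.}, 6(3), 1977.
\end{thebibliography}

\end{document}
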